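\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ft}{\mathfrak t}
\newcommand{\tr}{\operatorname{tr}}

\title{The Exceptional Exponents in Saari's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Saari conjectured that a motion of $n$ bodies with constant moment of inertia is a
rigid rotation, and that a motion with constant configurational measure keeps its shape.
We prove both statements, for any number of positive masses in three-dimensional space,
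when the potential is $r^{-\alpha}$ with $\alpha>0$ irrational.
We also show that for each $n$ only finitely many exponents can be exceptions, and we bound
their number. The Newtonian exponent $\alpha=1$ is not decided.
\end{abstract}

\maketitle

\section{Introduction}

The simplest motions of $n$ attracting bodies are those in which the whole system
turns like a solid. The moment of inertia of such a motion is constant. In 1970, Saari
\cite{Sa1} conjectured that no other motion has this property. He later proposed a
stronger statement, now called the \emph{homographic conjecture} \cite{Sa2,DFPS}.
Both questions were posed for Newton's law, and both have since been studied for general
power laws \cite{DFPS,FFOT,Rob}. This paper concerns the general power law.

We fix an integer $n\geq 2$, masses $m_1,\ldots,m_n>0$ and an exponent $\alpha>0$, and we
write $a=\alpha/2$. The bodies have distinct positions $x_1,\ldots,x_n\in\RR^3$, with
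squared distances $s_{ij}=|x_i-x_j|^2$. They obey the equations
\begin{equation}\label{eq:newton}
m_i\ddot x_i\;=\;\frac{\partial U}{\partial x_i},
\qquad\hbox{where}\quad U\;=\;\sum_{i<j}c_{ij}\,s_{ij}^{-a}.
\end{equation}
The $n$-body problem is the case $c_{ij}=m_im_j$. We allow arbitrary coefficients
$c_{ij}=c_{ji}>0$, and this freedom is essential to our proof.

\begin{defn}\label{def:motion}
A \emph{motion} is a solution of (\ref{eq:newton}) on an open time interval, with
center of mass at rest at the origin. Its \emph{moment of inertia} and its
\emph{configurational measure} are
\[
I\;=\;\sum_i m_i|x_i|^2\qquad\hbox{and}\qquad \mu\;=\;U I^{a}.
\]
The motion is \emph{homographic} if its configurations at any two times differ by a
rotation and a dilation. It is a \emph{relative equilibrium} if
$\dot x_i=\omega\times x_i$ for all $i$, with a constant vector $\omega$.
\end{defn}

The measure $\mu$ is invariant under rotations and dilations, so it is constant along
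every homographic motion. The following theorem gives the converse for all but finitely
many exponents.

\begin{theorem}\label{thm:main}
For each $n$ there is a finite set $E_n$ of rational numbers such that the following
hold for every positive $\alpha\notin E_n$ and all positive masses and coefficients:
\begin{enumerate}
\item Every motion with constant configurational measure is homographic.
\item Every motion with constant moment of inertia is a relative equilibrium.
\end{enumerate}
In particular, both statements hold for all $n$ when $\alpha$ is irrational.
The set $E_n$ has at most $n^{\kappa n^4}$ elements, where $\kappa$ is an absolute constant.
\end{theorem}

For three bodies and $\alpha=1$, statement (2) was proved by McCord \cite{McC} for equal
masses in the plane, and by Moeckel \cite{Mo1,Mo2} for all masses and in all dimensions.
Statement (1) is known for three bodies in the plane when $\alpha$ is $1$ or $2$
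\cite{FFOT}; see also \cite{DFPS}. For arbitrary $n$, there are results on collinear motions
\cite{DPS}, on generic vector fields \cite{SS}, and on the circular restricted problem
\cite{Zhou}. As far as we know, when $n\geq4$ neither (1) nor (2) had been established for all
positive masses at any exponent $\alpha>0$, even in the plane.
Some exceptions must be allowed, since (2) fails for $\alpha=2$. Our method does not
tell whether $1\in E_n$, so it leaves the Newtonian conjectures open.

The last part of the proof parallels the work of Cartwright and Sturmfels on eigenvalues of
tensors \cite{CS}. The normalized eigenvalues of a symmetric tensor are, up to a constant
factor, the critical values of a form on the sphere. They are finite in number
because they make up the image of a variety under a projection, and this image has measure zero
by Sard's theorem. A count of the connected components of the variety then bounds their
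number. Our finiteness argument is similar, with the exponent in place of the eigenvalue, and we
follow them in counting components.

The main work is the step that corresponds to Sard's theorem. For this we combine a
maximum principle with Ax's theorem on functional transcendence \cite{Ax}.
Wang \cite{Wang}, Am\'endola and Rodriguez \cite{AR}, and Okuno \cite{Ok} recently used
Ax's theorem to exclude arcs of critical points of Gaussian mixtures. Here we use it to
deform a hypothetical counterexample to (1), and we reach a contradiction by deforming an
extremal one.

Section~\ref{sec:measure} describes a conserved quantity that detects homographic motions.
Section~\ref{sec:arcs} proves the form of Ax's theorem that we need.
Irrational exponents are treated in Section~\ref{sec:irrational}, and
Section~\ref{sec:count} completes the proof of Theorem~\ref{thm:main}.

\section{Motions of Constant Measure}\label{sec:measure}

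Let $K=\frac12\sum_i m_i|\dot x_i|^2$ be the kinetic energy. Motions are real analytic,
and they conserve the energy $h=K-U$ and the angular momentum
$J=\sum_i m_i\,x_i\times\dot x_i$. Since $U$ is homogeneous of degree $-\alpha$, we have the
Lagrange--Jacobi identity
\begin{equation}\label{eq:LJ}
\ddot I\;=\;4K-2\alpha U\;=\;4h+(4-2\alpha)\,U .
\end{equation}
We shall measure the failure of a motion to be homographic by the quantity
\[
Q\;=\;2IK-\tfrac14\dot I^2-|J|^2 .
\]
This is a polynomial in the positions and velocities, and it does not involve the
coefficients $c_{ij}$. The two propositions in this section are classical for
$c_{ij}=m_im_j$; see \cite{AC,DFPS,Sa2}. We include proofs because we need them for
arbitrary coefficients.

\begin{proposition}\label{prop:Q}
Every motion satisfies $Q\geq0$. If $\mu$ is constant then $Q$ is constant. If $Q$
vanishes identically then the motion is homographic, and if in addition $I$ is constant
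then it is a relative equilibrium.
\end{proposition}

\begin{proof}
Set $\lambda=\dot I/(2I)$ and $\omega=J/I$. Expanding the squares gives Sundman's identity
\[
\frac QI\;=\;\sum_i m_i\Bigl(|\dot x_i-\lambda x_i-\omega\times x_i|^2+(\omega\cdot x_i)^2\Bigr).
\]
Hence $Q\geq0$. If $Q\equiv0$ then $\dot x_i=\lambda x_i+\omega\times x_i$ for all $i$, so
the configuration changes only by a dilation and a rotation about $J$. When $I$ is constant,
$\lambda$ is zero and $\omega$ is constant.

If $\mu$ is constant then $\dot K=\dot U=-aU\dot I/I$. Using (\ref{eq:LJ}), we find
\[
\dot Q\;=\;2\dot IK-\alpha U\dot I-\tfrac12\dot I\,(4K-2\alpha U)\;=\;0.\qedhere
\]
\end{proof}

The converse goes back to Lagrange and Pizzetti. Our proof uses Gram matrices, in the
manner of Albouy and Chenciner \cite{AC}.

\begin{proposition}\label{prop:shape}
Suppose $\alpha\neq2$. If all the ratios $s_{ij}/I$ are constant along a motion, then
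$Q=0$.
\end{proposition}

\begin{proof}
The hypothesis makes $\mu$ constant, so $C^2=Q+|J|^2$ is a constant. If $C=0$ then $Q=0$,
so we assume $C>0$. Let $R=\sqrt I$, and let $\xi$ be the $3\times n$ matrix with columns
$\sqrt{m_i}\,x_i/R$. Its Gram matrix $B=\xi^T\xi$ is constant, because the mutual
distances determine the Gram matrix of a centered configuration. The equations
(\ref{eq:newton}) read
\[
\frac{d^2}{dt^2}(R\,\xi)\;=\;-R^{-\alpha-1}\,\xi A .
\]
Here $A$ is a constant symmetric matrix: it is the Laplacian of the complete graph with edge
weights $\alpha c_{ij}(s_{ij}/I)^{-a-1}$, with its $(i,j)$ entry divided by
$\sqrt{m_im_j}$. Thus $A$ is positive semidefinite. Its kernel is spanned by the vector
$(\sqrt{m_1},\ldots,\sqrt{m_n})$, and $\xi$ annihilates that vector.

Introduce a new time $\tau$ by $d\tau=dt/R^2$, and denote derivatives in $\tau$ by primes.
The left side above equals $\ddot R\,\xi+R^{-3}\xi''$. With $Y=R^{2-\alpha}$, the identity
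(\ref{eq:LJ}) becomes $R^3\ddot R=C^2-\alpha\mu Y$. Therefore
\begin{equation}\label{eq:xi}
\xi''=-\xi N,\qquad\hbox{where}\quad N=C^2\,{\rm Id}+YA_1\quad\hbox{and}\quad
A_1=A-\alpha\mu\,{\rm Id}.
\end{equation}
The matrix $\rho=\xi^T\xi'$ is skew-symmetric because $B'=0$. From $B''=0$ we get
$2\,\xi'^T\xi'=BN+NB$. Differentiating this equation gives
\[
2Y(\rho A_1-A_1\rho)\;=\;Y'\,(BA_1+A_1B).
\]
We multiply by $A_1$ and take traces. The left side contributes zero, so
$Y'\tr(A_1BA_1)=0$. The trace $\tr(A_1BA_1)$ is constant, and it is the squared norm of $\xi A_1$.
Hence either $\xi A_1\equiv0$ or $Y$ is constant. In the first case $\xi''=-C^2\xi$. In the
second case $R$ is constant because $\alpha\neq2$, so $C^2=\alpha\mu Y$ and $\xi''=-Y\xi A$.

In both cases there is a constant orthogonal change of basis in $\RR^n$ after which
each nonzero column $u_j$ of $\xi$ satisfies $u_j''=-\nu_j^2u_j$ with $\nu_j>0$. Write
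$u_j={\rm Re}(b_je^{\mathrm i\nu_j\tau})$ with $b_j\in\CC^3\setminus\{0\}$. The products
\[
2\,u_j\cdot u_k\;=\;{\rm Re}\bigl(b_j\cdot b_k\,e^{\mathrm i(\nu_j+\nu_k)\tau}\bigr)
+{\rm Re}\bigl(b_j\cdot\overline{b_k}\,e^{\mathrm i(\nu_j-\nu_k)\tau}\bigr)
\]
are constant. It follows that $b_j\cdot b_k=0$ for all $j,k$, and that
$b_j\cdot\overline{b_k}=0$ whenever $\nu_j\neq\nu_k$. A totally isotropic subspace of $\CC^3$
has dimension at most one. So all the $b_j$ are proportional, and all the $\nu_j$ are equal to
one number $\nu$. This means that the columns of $\xi$ lie in one plane and rotate in it
together with angular speed $\nu$. Since $\tr B=1$, we obtain
$C^2=\tr(\xi'^T\xi')=\nu^2=|J|^2$, that is, $Q=0$.
\end{proof}

\begin{example}\label{ex:two}
Let $\alpha=2$. Then (\ref{eq:LJ}) says $\ddot I=4h$, so any initial data with $h=0$ and
$\dot I=0$ produce a motion with constant $I$. For $n\geq3$, such data can be chosen with
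$\dot s_{12}\neq0$. This well-known family shows that $2\in E_n$ for all $n\geq3$. \qed
\end{example}

\section{Zariski Closures of Arcs}\label{sec:arcs}

The relation $y=c\,s^{-a}$ is not algebraic when $a$ is irrational. So we expect the
Zariski closure of an arc on which this relation holds to contain points with other values of
$c$. The next proposition makes this precise. It is a version of Ax's theorem \cite{Ax},
and the proof is his argument in geometric form.

Let $X$ be the complement of a hypersurface, defined over $\RR$, in a complex affine space. Let
$s_1,\ldots,s_k,y_1,\ldots,y_k$ be nowhere vanishing regular functions on $X$, also defined over
$\RR$. Near a real point where they are all positive, we consider the map
\[
\Phi\;=\;(\log y_1+a\log s_1,\;\ldots,\;\log y_k+a\log s_k).
\]

\begin{proposition}\label{prop:ax}
Suppose $a$ is irrational. Let $\gamma$ be a real analytic map from an open interval to
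$X(\RR)$, along which the $s_e$ and $y_e$ are positive and $\Phi$ has a constant value
$\Phi_0$. Let $Z\subseteq X$ be the Zariski closure of its image, and let $r$ be the
dimension of the linear span of the vectors $\frac{d}{dt}\log s(\gamma(t))\in\RR^k$.

Then there exist a time $t_1$ and a subspace $W\subseteq\RR^k$, defined over $\QQ(a)$ and
of dimension at least $r$, such that $\Phi$ maps every sufficiently small neighborhood of
$\gamma(t_1)$ in $Z(\RR)$ onto a neighborhood of $\Phi_0$ in $\Phi_0+W$.
\end{proposition}

\begin{proof}
Since $\gamma$ is analytic, $Z$ is irreducible and every subarc of $\gamma$ is Zariski
dense in $Z$. Since $\gamma$ is real, $Z$ is defined over $\RR$. Consider the lattice of integer
vectors $(p,q)$ for which the monomial $s^py^q$ is constant on $Z$, and let
$\ft\subseteq\CC^k\times\CC^k$ be its annihilator. This subspace is defined over $\QQ$.

The vector-valued $1$-form $\Theta=(d\log s,\,d\log y)$ on the smooth locus of $Z$ takes
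its values in $\ft$. We claim that its values on any dense open subset span $\ft$.
Suppose a vector $(p,q)\in\CC^{2k}$ annihilates these values. Write
$(p,q)=\sum_j\beta_j\,(p^{(j)},q^{(j)})$, where the vectors $(p^{(j)},q^{(j)})$ are integral and
the $\beta_j\in\CC$ are linearly independent over $\QQ$. The monomials
$f_j=s^{p^{(j)}}y^{q^{(j)}}$ satisfy $\sum_j\beta_j\,d\log f_j=0$ on $Z$. Taking the residue along a
prime divisor $\Delta$ of a normal projective model of $Z$, we get
$\sum_j\beta_j\,{\rm ord}_\Delta(f_j)=0$. Hence each $f_j$ has no zeros or poles, and so
it is constant. Thus $(p,q)$ annihilates $\ft$, which proves the claim.

Define $\pi(\sigma,\eta)=\eta+a\sigma$ and $W_\CC=\pi(\ft)$. This subspace of $\CC^k$ is defined over
$\QQ(a)$, and we let $W$ be its set of real points. The form $\theta=\pi\circ\Theta$ is
algebraic, and locally it equals $d\Phi$. Let $Z^\circ$ be the Zariski open set of smooth points $z$
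at which $W_z=\theta(T_zZ)$ has maximal dimension. The assignment $z\mapsto W_z$ is a
morphism from $Z^\circ$ to a Grassmannian. Choose $t_1$ with $\gamma(t_1)\in Z^\circ$.

Near $\gamma(t_1)$, the map $\Phi$ is holomorphic of constant rank on $Z$. By the rank
theorem, the image of a small neighborhood is a complex manifold, and its tangent space at
$\Phi(z)$ is $W_z$. Since $\Phi\circ\gamma$ is constant, $W_{\gamma(t)}$ is constant for $t$ near
$t_1$. This subarc is Zariski dense, so $W_z$ is constant on all of $Z^\circ$. By the claim,
its value is $W_\CC$. Now, $Z(\RR)$ is a manifold near the smooth point $\gamma(t_1)$, and its
tangent spaces complexify to those of $Z$. Therefore $\Phi$ restricts to a submersion from a
neighborhood of $\gamma(t_1)$ in $Z(\RR)$ to $\Phi_0+W$. A submersion is an open map.

It remains to bound the dimension of $W$. For $b\in\CC$, let
$\ft_b=\{(\sigma,\eta)\in\ft:\eta+b\sigma=0\}$. The space $\ft_a$ contains all the vectors
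$\Theta(\dot\gamma(t))$, so $\dim\ft_a\geq r$. Because $a$ is irrational, some field
automorphism of $\CC$ sends $a$ to a number $b\neq a$. This automorphism preserves $\ft$ and
carries $\ft_a$ onto $\ft_b$, so $\dim\ft_b\geq r$. On $\ft_b$ we have
$\pi(\sigma,\eta)=(a-b)\sigma$, and hence $\pi$ is injective there. We conclude that
$\dim W\geq r$.
\end{proof}

\begin{example}\label{ex:power}
Let $k=1$ and $X=(\CC^*)^2$, and take $\gamma(t)=(t,t^{-a})$ for $t>0$. If $a$ is
irrational then $Z=X$ and $W=\RR$. If $a=p/q$ is rational then $Z$ lies in the curve
$s^py^q=1$, and $\Phi$ is zero at all positive points of $Z$. So the proposition fails for every
rational $a$. \qed
\end{example}

\section{Irrational Exponents}\label{sec:irrational}

We now come to the result that takes the place of Sard's theorem.

\begin{theorem}\label{thm:irrational}
If $\alpha$ is irrational then every motion with constant $\mu$ satisfies $Q=0$.
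\end{theorem}

\begin{proof}
Suppose that some motion has $\mu\equiv\mu_0$ and $Q\equiv Q_0>0$. Let $h_0$ and $J_0$ be its
energy and angular momentum. We choose the origin of time so that either $\dot I(0)\neq0$ or $I$
is constant, and we set $I_0=I(0)$. Write $P$ for the set of pairs $e=\{i,j\}$.

The masses and the exponent will stay fixed, but the coefficients will vary. Let
$\mathcal F$ be the set of triples $(c,x,v)$, with $c\in\RR_{>0}^P$, such that the motion with
coefficients $c$, initial positions $x$ and initial velocities $v$ satisfies
\begin{equation}\label{eq:family}
\mu\equiv\mu_0,\qquad h=h_0,\qquad J=J_0,\qquad Q\equiv Q_0,\qquad I(0)=I_0 .
\end{equation}
This set is nonempty. All its members have the same initial potential
$U_0=\mu_0I_0^{-a}$, the same initial kinetic energy $h_0+U_0$, and hence the same value of
$\dot I(0)^2$. By (\ref{eq:LJ}), they all satisfy $\ddot I=4h_0+(4-2\alpha)\mu_0I^{-a}$. Thus either
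every member has $\dot I(0)\neq0$, or every member has $I\equiv I_0$.

\smallskip
\emph{Step 1: An extremal motion.}
Choose positive numbers $\ell_e$, for $e\in P$, that are linearly independent over the
countable field $\QQ(a)$, and define
\[
L(c)\;=\;\sum_{e\in P}\ell_e\log c_e .
\]
We claim that $L$ attains a maximum on $\mathcal F$. The positions and velocities are bounded
on $\mathcal F$, because $I$ and $K$ have fixed initial values. Each term of $U$ is positive, so
\begin{equation}\label{eq:bound}
c_e\;\leq\;U_0\,s_e^{\,a}\qquad\hbox{for all }e\in P .
\end{equation}
Hence the $c_e$ are bounded above. On a subset where $L$ is bounded below, the $c_e$ are then
bounded away from zero, and by (\ref{eq:bound}) so are the $s_e$. The constancy of $\mu$ is
equivalent to the vanishing of all its time derivatives at $t=0$, and these are continuous
functions of $(c,x,v)$ away from collisions. The constancy of $Q$ follows from that of $\mu$.
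So the superlevel sets of $L$ in $\mathcal F$ are compact, and the claim follows.
From now on, $c$ and $x(t)$ denote the coefficients and the motion of a maximizer.

\smallskip
\emph{Step 2: Its Zariski closure.}
Add an index $0$ to $P$, and put $s_0=I$ and $c_0=1$. Each $s_e$, for $e\in P\cup\{0\}$,
is a quadratic polynomial in $x$. Let $X$ be the complex variety with coordinates $x$, $v$ and
$y=(y_e)_{e\in P\cup\{0\}}$, on which all the $s_e$ and $y_e$ are required to be nonzero.
The equations
\begin{equation}\label{eq:field}
\dot x_i=v_i,\qquad
m_i\dot v_i=-\alpha\sum_{j\neq i}\frac{y_{ij}}{s_{ij}}\,(x_i-x_j),\qquad
\dot y_e=-a\,y_e\,\frac{\dot s_e}{s_e}
\end{equation}
define a regular vector field $D$ on $X$. The products $y_es_e^a$ are constant along any
real integral curve with $y>0$, and the curve solves (\ref{eq:newton}) with these
constants, for $e\in P$, as coefficients. Our extremal motion lifts to the integral curve
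\[
\gamma(t)\;=\;\bigl(x(t),\,\dot x(t),\,(c_e\,s_e(t)^{-a})_e\bigr).
\]
Let $Z$ be its Zariski closure in $X$. If a regular function $f$ vanishes along $\gamma$ then so
does $Df$. By Taylor expansion, every integral curve that meets $Z$ is contained in $Z$.
The following polynomial identities hold along $\gamma$, and therefore on $Z$:
\begin{equation}\label{eq:identities}
\sum_{e\in P}y_e=\mu_0\,y_0,\quad K-\sum_{e\in P}y_e=h_0,\quad J=J_0,\quad Q=Q_0,\quad
\sum_i m_ix_i=0 .
\end{equation}
If $I$ is constant along $\gamma$ then the identity $I=I_0$ holds on $Z$ as well.

\smallskip
\emph{Step 3: A direction of increase.}
We apply Proposition~\ref{prop:ax} to $\gamma$, and we claim that $r\geq2$. If not, then
$\log s_e(t)=\log s_e(0)+u(t)\,d_e$ for all $e\in P\cup\{0\}$, with constants $d_e$ and a
continuous function $u$. Lagrange's identity $\sum_{i<j}m_im_js_{ij}=I\sum_i m_i$ shows that a sum
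\[
\sum_{e\in P}b_e\exp\bigl(u\,(d_e-d_0)\bigr),\qquad\hbox{with all }b_e>0,
\]
takes the same value for all $u$ in the range of $u(t)$. If that range is not a point, we
differentiate twice in $u$ and find $d_e=d_0$ for all $e$. In either case the ratios
$s_{ij}/I$ are constant. Proposition~\ref{prop:shape} then gives $Q_0=0$, a contradiction.

Hence $\dim W\geq2$. Since $W$ is defined over $\QQ(a)$, it contains a nonzero vector $w$ with
entries in $\QQ(a)$ and with $w_0=0$. By the choice of $\ell$, the number
$\sum_{e\in P}\ell_ew_e$ is not zero. After changing the sign of $w$, we may assume that it is
positive.

\smallskip
\emph{Step 4: A better motion.}
Proposition~\ref{prop:ax} provides points $z_\varepsilon\in Z(\RR)$, for small
$\varepsilon>0$, such that $\Phi(z_\varepsilon)=\Phi_0+\varepsilon w$ and
$z_\varepsilon\to\gamma(t_1)$ as $\varepsilon\to0$. Let $\gamma_\varepsilon$ be the integral curve
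of $D$ with $\gamma_\varepsilon(t_1)=z_\varepsilon$. It lies in $Z$, and it is a motion with
coefficients $c_e\exp(\varepsilon w_e)$. Because $w_0=0$, the relation $y_0=I^{-a}$ still holds
along $\gamma_\varepsilon$. So (\ref{eq:identities}) shows that this motion satisfies the first
four conditions in (\ref{eq:family}).

If $I$ is constant along $\gamma$ then the fifth condition holds too. Otherwise,
$I-I_0$ changes sign at $t=0$ along $\gamma$. The curves $\gamma_\varepsilon$ converge uniformly to
$\gamma$ on a compact interval that contains $0$ and $t_1$ in its interior. So, for small
$\varepsilon$, we have $I=I_0$ at some point of $\gamma_\varepsilon$, and we take that point as
the initial condition. In both cases we obtain a member of $\mathcal F$ at which $L$ has the
value $L(c)+\varepsilon\sum_e\ell_ew_e>L(c)$. This contradicts Step~1.
\end{proof}

The positivity hypothesis in Theorem~\ref{thm:irrational} cannot be dropped, whatever the
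exponent. The following example is due to Roberts \cite{Rob}.

\begin{example}\label{ex:roberts}
Let $n=5$ and $c_{ij}=m_im_j$. Put four unit masses at $(\pm\cos\nu t,0,0)$ and
$(0,\pm\sin\nu t,0)$, where $\nu^2=2\alpha$ and $0<\nu t<\pi/2$, and put the mass
$-2^{-\alpha-1}$ at the origin. On each outer body, the force from the center cancels the force from
the opposite body. The two adjacent bodies are at distance $1$, and they produce the acceleration
$-2\alpha x_i$. Hence this is a solution of (\ref{eq:newton}). It has $I\equiv2$ and $U\equiv4$, yet the
rhombus changes its shape. Step~1 breaks down here, because (\ref{eq:bound}) requires the
terms of $U$ to be positive. \qed
\end{example}

\section{Counting the Exceptional Exponents}\label{sec:count}

We define $E_n$ to consist of the number $2$ together with all $\alpha>0$ for which some motion of $n$
bodies, with some positive masses and coefficients, has constant $\mu$ and $Q>0$.
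By Theorem~\ref{thm:irrational}, every element of $E_n$ is rational. To count these
elements, we use two published bounds.

The first is due to Gabrielov \cite{Gab}. Consider a polynomial of degree at most $p$ and a
polynomial vector field of degree at most $q$ on $\CC^N$, and a point where the vector field is
not zero. Then the restriction of the polynomial to the integral curve through that point
either vanishes identically, or vanishes there to order at most
\begin{equation}\label{eq:gabrielov}
2^{2N-1}\sum_{i=1}^N\bigl(p+(i-1)(q-1)\bigr)^{2N}.
\end{equation}
The second is due to Milnor \cite{Mil}. A subset of $\RR^N$ defined by polynomial equations of degree
at most $d$ has at most $d(2d-1)^{N-1}$ connected components.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\alpha\notin E_n$. A motion with constant $\mu$ has $Q\equiv0$, so it is homographic by
Proposition~\ref{prop:Q}. This proves (1). If $I$ is constant then so is $U$, by
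(\ref{eq:LJ}) and since $\alpha\neq2$. Hence $\mu$ is constant and $Q\equiv0$, and
Proposition~\ref{prop:Q} gives (2).

We now show that $E_n$ is finite. Take as unknowns the exponent $\alpha$, the masses $m_i$,
their reciprocals $\hat m_i$, the vectors $x_i$ and $v_i$, and numbers $y_e$ and $\hat s_e$ for
$e\in P$. There are $N=n^2+7n+1$ of them. Let $D$ be the polynomial vector field of degree $5$ that
keeps $\alpha$, $m$ and $\hat m$ constant and satisfies
\begin{align*}
Dx_i&=v_i, &
Dv_i&=-\alpha\,\hat m_i\sum_{j\neq i}y_{ij}\,\hat s_{ij}\,(x_i-x_j),\\
Dy_{ij}&=-\alpha\,y_{ij}\,\hat s_{ij}\,(x_i-x_j)\cdot(v_i-v_j), &
D\hat s_{ij}&=-2\,\hat s_{ij}^{\,2}\,(x_i-x_j)\cdot(v_i-v_j).
\end{align*}
Motions with arbitrary positive masses and coefficients correspond exactly to the integral
curves of $D$ that start at real points with
\begin{equation}\label{eq:physical}
m_i\hat m_i=1,\quad s_e\hat s_e=1,\quad \sum_i m_ix_i=\sum_i m_iv_i=0,\quad
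\alpha>0,\quad m_i>0,\quad y_e>0 .
\end{equation}
The coefficients are recovered as $c_e=y_es_e^a$, and the potential is $U=\sum_e y_e$.
The polynomial $G=2I\cdot DU+\alpha U\cdot DI$ has degree at most $8$, and along a motion it equals
$2I^{1-a}\dot\mu$.

Let $k_0$ be the number (\ref{eq:gabrielov}) for $p=8$ and $q=5$, so that $k_0\leq n^{O(n^2)}$. Let
$S\subset\RR^N$ be the semialgebraic set defined by (\ref{eq:physical}) together with
\[
Q>0\qquad\hbox{and}\qquad G=DG=\cdots=D^{k_0}G=0 .
\]
The inequality $Q>0$ forces $v\neq0$, so $D$ has no zeros on $S$. By Gabrielov's bound, $S$ is precisely
the set of initial data of motions with constant $\mu$ and $Q>0$. Apart from the number $2$,
the set $E_n$ is thus the image of $S$ under projection to the coordinate $\alpha$. By the
Tarski--Seidenberg theorem, this image is a finite union of points and intervals. It contains no
irrational number, so it is finite.

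Finally, we replace each strict inequality $f>0$ in the definition of $S$ by an equation
$fu^2=1$ in a new unknown $u$. This gives a real algebraic set that projects onto $S$. It is
defined by equations of degree at most $n^{O(n^2)}$ in $O(n^2)$ unknowns, since $D^kG$ has degree at most
$8+4k$. By Milnor's bound, it has at most $n^{O(n^4)}$ connected components. The coordinate
$\alpha$ takes only finitely many values, so it is constant on each component. This proves the
bound on the size of $E_n$.
\end{proof}

\begin{remark}
Two cases lie outside the reach of this argument. The first is that of any prescribed rational
exponent, such as $\alpha=1$, where Example~\ref{ex:power} shows that the deformation in Step~4 need
not exist. The second is motion in dimension four or more. There a rigid motion can have several
frequencies \cite{AC}, so the proof of Proposition~\ref{prop:shape} fails, and the extremal motion
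might be rigid. It would be interesting to know whether $E_n$ contains any number other than~$2$.
\end{remark}

\end{document}
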